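# The sharp Sobolev threshold for subconformal semilinear wave equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Sobolev threshold for local well-posedness of $\Box u=\pm|u|^{p-1}u$ for all $n\ge3$ and $1<p<1+\frac4{n-1}$. In every dimension $n\geq4$ there is a range of powers for which the threshold lies strictly above the exponents predicted by the symmetries, and strictly below the previously known sufficient exponent. This disproves a conjecture of Tao. We also prove norm inflation for the defocusing equation at all nonnegative regularities below the Lorentz exponent, for all $n\ge2$. This answers a question left open by Christ–Colliander–Tao and Forlano–Okamoto.

## 1. Introduction

Consider real solutions on $\mathbb R^{1+n}$ of
$$\Box u=F(u):=\pm|u|^{p-1}u,\qquad u[0]:=(u,\partial_tu)(0)\in\mathcal H^s:=H^s\times H^{s-1},\tag{1.1}$$
where $\Box=\partial_t^2-\Delta$ and the minus sign is defocusing. Throughout, $1<p<1+\frac4{n-1}$. In this range the scaling exponent is smaller than the Lorentz exponent
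$$s_L=\frac{n+1}4-\frac1{p-1}.$$

*Local well-posedness* means existence, uniqueness in the intersection of $C_t\mathcal H^s$ with an auxiliary space, and continuous dependence. *Norm inflation* means that for every $\epsilon>0$ there are a solution with $C_c^\infty$ data and a time $T<\epsilon$ such that $\|u[0]\|_{\mathcal H^s}<\epsilon$ and $\|u(T)\|_{H^s}>1/\epsilon$. The solution is the one given by the well-posedness theory at higher regularity. In the defocusing case it is the global finite-energy solution [GV].

### Previous results

Let $n\ge3$ and $\max(0,s_L)<s\le\frac12$. By work of Kapitanski [Ka], Lindblad–Sogge [LS], Keel–Tao [KT] and Tao [T], (1.1) is locally well-posed if also
$$s\ge s_T:=\frac{n(p-1)-3}{2(2p-1)}.\tag{1.2}$$
See [T, Proposition 1.1 and Theorem 1.2]. Condition (1.2) is a restriction only when $n\ge4$. Tao conjectured that it can be removed [T, §1], and it is described as artificial in [CCT].

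The focusing equation is ill-posed for $s<s_L$, because small data can blow up in arbitrarily short time [LS]. For the defocusing equation, Christ, Colliander and Tao [CCT] proved norm inflation at positive regularities below scaling (for sufficiently smooth $F$) and below $\frac12-\frac1p$. Forlano and Okamoto [FO] proved it for all $s<0$ and integer powers $u^k$. Both papers record the remaining defocusing range below $s_L$ as open.

### New results

Define
$$s_1=\frac{n(p-1)-3}{2(3p-1)},\qquad s_2=\frac{(2n-1)(p-1)-6}{4(2p-1)},\qquad s_*=\max\{0,s_L,s_1,s_2\}.$$

**Theorem 1.** *Let $n\ge3$, with either sign in (1.1).*

*(a) The problem is locally well-posed for $s_*<s\le\frac12$.*

*(b) It is ill-posed for $0\le s<s_*$. If $s_*>s_L$, norm inflation holds in this range for both signs.*

**Theorem 2.** *Let $n\ge2$. The defocusing equation has norm inflation for every $0\le s<s_L$.*

When $s_*=s_L$, Theorem 1(b) follows from Theorem 2 and the focusing result of [LS].

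Both new exponents occur:

| $(n,p)$ | conjectured threshold | true threshold | known sufficient exponent |
|---|---|---|---|
| $(4,9/5)$ | $0$ | $s_1=1/44$ | $1/26$ |
| $(13,13/10)$ | $1/6$ | $s_2=15/64$ | $9/32$ |

For $n\ge4$, the sufficient condition $p\le1+3/n$ of [LS] for well-posedness in $L^2\times H^{-1}$ is therefore necessary. By [LS], Theorem 2 is also sharp for $n=2$, $p\geq3$. For the planar cubic equation it extends norm inflation from $s<1/6$ to $s<1/4$. We do not treat the endpoint $s=s_*$ when $s_*>\max(0,s_L)$.

### Method

All the counterexamples use three waves that resonate to produce a fourth of much lower frequency. The positive result rests on a converse: to radiate at low frequency, a wave must locally contain two separated directions, and waves with separated directions cannot overlap for long.

We use Tao's two-scale spaces [T] and angular decompositions in the spirit of [TVV, BG]. Lemma 4.1 adapts the refined decoupling argument of [GIOW]; see [GHLW] for the cone. Section 5 follows the principle of Bejenaru–Tao [BT]. Section 6 combines the Lorentz boosts of [LS] with the profile method of [JMR]. Resonant creation of modes was used for norm inflation in [CDS].

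**Notation.** Frequencies $M,N,m$ are dyadic, and $P_N$ is a Littlewood–Paley projection, with $P_1$ containing the low frequencies. The symbol $\lessapprox$ allows an arbitrarily small power of $N$ in Section 3, and of $M$ in Section 4. A *wave* is a function $e^{-it|\nabla|}f$. Its *directions* are the vectors $\xi/|\xi|$ with $\xi\in\operatorname{supp}\hat f$. We write $z=(t,x)$.

## 2. Exponents

Put
$$\alpha=\frac{p-1}2,\quad \gamma=\frac{n+1}{n-1},\quad \frac1{r(\kappa)}=\frac12-\frac{2\kappa}{n-1},\quad \delta_0(s)=n\alpha-\frac32-(2p-1)s.$$
The conditions $s<s_T$, $s>s_1$ and $s>s_2$ say that $\delta_0>0$, $\delta_0<ps$ and $\delta_0<\alpha/2$, respectively.

By the known results, it suffices to prove Theorem 1(a) for $n\ge4$ and $s_*<s<s_T$. We assume this in Sections 2–4.

**Lemma 2.1.** *For $\delta>\delta_0(s)$ sufficiently close to $\delta_0(s)$,*
$$\delta<ps,\qquad 2\delta<\alpha,\qquad 2(ps+\delta)<(n-1)\alpha-1<1,\qquad s+\delta+\alpha<\tfrac12,\tag{2.1}$$
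$$\delta<\frac{n-3}{4n},\qquad (n-1)\delta^2<s(1+2\delta),\qquad k:=\frac{2\delta}\alpha<\frac{n-3}2.\tag{2.2}$$

*Proof.* The inequalities are strict, so take $\delta=\delta_0$. The condition $s>s_L$ is equivalent to each of
$$2(ps+\delta)<(n-1)\alpha-1,\qquad s+\delta+\alpha<\tfrac12,\qquad (n-1)\alpha<2-2\alpha(1-2s).$$
This gives (2.1) and $p<2$.

From $\delta<ps$ we get $\delta(3-\frac1p)<n\alpha-\frac32$ and $\delta(1+\frac1p)<\frac12-\alpha$. The latter and $\alpha>2\delta$ give $\delta<\frac17$, which proves the first part of (2.2) for $n\ge7$. Eliminating $\alpha$ gives
$$\delta\Big(n+3+\frac{n-1}p\Big)<\frac{n-3}2,$$
which suffices if $p\le\frac{n-1}{n-3}$. This holds for $n=4,5$. It holds for $n=6$ because $5\alpha<2-4\alpha^2$ forces $\alpha<\frac13$.

Since $(n-1)\delta<1$, the second part is clear if $s\ge\delta$. Suppose $s<\delta$. It suffices to show $p(n-1)\alpha\le2(1+\alpha)$, since then $p(n-1)\delta<1+2\delta$. For $\alpha\ge\frac15$, use $(n-1)\alpha<2-\frac{10}7\alpha$. For $\alpha\le\frac15$, use
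$$(n-1)\alpha=\tfrac32-\alpha+\delta+(2p-1)s<\tfrac32+2\alpha^2.$$

Finally, $k<1$. For $n=4$ we have $\delta<\frac1{16}$ and $\alpha>\frac38$, so $k<\frac13$. ∎

Fix such a $\delta$, and set $\varepsilon=\delta-\delta_0(s)>0$ and $\beta=\frac12-ps-\delta>0$.

## 3. Smoothing of the first iterate

**Proposition 3.1.** *Let $u=\operatorname{Re}e^{-it|\nabla|}f$ have frequencies $|\xi|\ge1$, and let $\phi=e^{-it|\nabla|}\phi_0$ have frequencies $|\xi|\sim N\geq1$. For $T\le1$,*
$$\Big|\int_0^T\!\!\int F(u)\phi\Big|\lessapprox N^{1-s-\varepsilon}\|f\|_{H^s}^p\|\phi_0\|_2.$$

### 3.1. Reduction to separated directions

Since $s>0$ and $p<2$, the Hölder and Bernstein inequalities let us discard the frequencies of $u$ above $N^C$. Rescale by $N$. As $n\alpha-1-ps+\beta=1-s-\varepsilon$, we must prove
$$\Big|\int_{0\le t\le NT}F(u)\phi\Big|\lessapprox N^\beta\|f\|_{\dot H^s}^p\|\phi_0\|_2,\tag{3.1}$$
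where $\phi$ now has frequencies $\sim1$.

**Lemma 3.2.** *Let $U=(u,v)=\operatorname{Re}e^{-it|\nabla|}f$ have frequencies in $[N^{-C},N^C]$, with $\|f\|_{\dot H^s}\le1$. Let $\phi$ have frequencies $\sim1$, with $\|\phi_0\|_2\le1$. Let $\ell$ be a linear form on $\mathbb R^{1+n}$ of norm $O(1)$ such that*
$$\int_{\ell(z)\in I}|e^{-it|\nabla|}h|^2\,dz\lesssim|I|\,\|h\|_2^2\tag{3.2}$$
*for all intervals $I$ and all $h$ with frequencies among those of $f$ and $\phi_0$. Let $\mathcal S=\{\ell\in I\}$, where $|I|\le L$ and $1\le L\le N$.*

*(i) If $L\sim1$, then $\int_{\mathcal S}|U|^p|\phi|\lessapprox1$.*

*(ii) If the directions of $v$ and $\phi$ are separated by a fixed $c>0$, then*
$$\Big|\int_{\mathcal S}\big(F(u+v)-F(u)\big)\phi\Big|\lessapprox L^\beta.$$

We first deduce (3.1). Choose nested partitions of the sphere into sets $\sigma$ of diameter at most $\varrho$, for dyadic $N^{-1/2}\le\varrho\le2$. Start with the whole sphere, and let each $\varrho$-ball meet $O(1)$ sets. Let $\phi_\sigma$ be the part of $\phi$ with directions in $\sigma$, and $u_\sigma$ the part of $u$ with directions within $\varrho$ of $\sigma$. Writing $\hat\sigma$ for the parent of $\sigma$,
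$$F(u)\phi=\sum_{\varrho\le1}\sum_\sigma\big(F(u_{\hat\sigma})-F(u_\sigma)\big)\phi_\sigma+\sum_{\sigma\text{ finest}}F(u_\sigma)\phi_\sigma.$$
For $\varrho\sim1$, the lemma applies with $\ell=t$. Otherwise rotate so that $e_1\in\sigma$, and apply the conformal linear map
$$(t+x_1,\ t-x_1,\ x')\mapsto(\varrho^2(t+x_1),\ t-x_1,\ \varrho x').\tag{3.3}$$
It has Jacobian $\varrho^{n+1}$ and maps waves to waves. On the sector in question it preserves the size of frequencies and multiplies norms of data by $\sim\varrho^{(n-1)/2}$. The directions of $u_{\hat\sigma}-u_\sigma$ and $\phi_\sigma$ become $c$-separated. Conservation of $L^2$ gives (3.2) for $\ell=\varrho^2t$, and $L=N\varrho^2$. Thus the term indexed by $\sigma$ contributes
$$\lessapprox\varrho^{(n-1)\alpha-2+2\beta}N^\beta\|f_{\hat\sigma}\|_{\dot H^s}^p\|\phi_\sigma(0)\|_2.$$
The exponent of $\varrho$ is positive by (2.1). Cauchy–Schwarz in $\sigma$ gives (3.1).

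### 3.2. Local masses

We now prove Lemma 3.2. Write $f=\sum f_\nu$, using unit frequency cubes centred at $\nu\in\mathbb Z^n$. Put $\omega_\nu=\nu/|\nu|$, and let $m_\nu$ be dyadic with $m_\nu\le|\nu|<2m_\nu$. Merge all cubes with $|\nu|$ below a large constant into one piece $\nu=0$, with $m_0=1$ and $\omega_0=e_1$.

Let $\varpi(z)=\langle z\rangle^{-2n-10}$, and define
$$\rho_\nu=|e^{-it|\nabla|}f_\nu|^2*\varpi,\qquad a_m^2=\sum_{m_\nu=m}\rho_\nu,\qquad \phi^*=(|\phi|^2*\varpi)^{1/2}.$$
Translation by $z$ changes these functions by at most a factor $C\langle z\rangle^C$. We use the standard almost orthogonality of unit frequency cubes in $L^2(\varpi)$.

For $\nu\neq0$ and $m=m_\nu$, stationary phase bounds the kernel of $e^{-it|\nabla|}$, smoothly localized to the cube, by
$$C\langle t/m\rangle^{-\frac{n-1}2}\Big\langle\frac{x-t\omega_\nu}{\langle t/m\rangle}\Big\rangle^{-10n}.\tag{3.4}$$
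The same bound holds on $|\xi|\sim1$ with $m=1$.

By [KT] and Minkowski's inequality, the norm of $a_m$ in $L^2_tL^{r(1/2)}_x$ is at most $Cm^{1/2}$ times the $L^2$ norm of its data (compare [KlT]). Interpolating with the $L^\infty_tL^2_x$ bound and (3.2) gives
$$\|1_{\mathcal S}a_m\|_{L^q_tL^{r(\kappa)}_x}\lessapprox L^{1/q-\kappa}m^{\kappa-s},\qquad s\le\kappa\le1/q\le\tfrac12.$$
For $m=1$, apply this argument to each dyadic frequency separately and sum.

Let $g\in\{0,\delta\}$. Use $\kappa=s+2g/p$ for $a_m$ and $\kappa=s$ for $a_{m'}$, with time exponents whose reciprocals sum to $1/p$. Also use $\phi^*\in L^2_tL^r_x$ for all $r\ge r(1/2)$. These choices are allowed by (2.1), and Hölder's inequality gives
$$\int_{\mathcal S}(a_ma_{m'})^{p/2}\phi^*\lessapprox m^gL^{\frac12-ps-g}.\tag{3.5}$$
The case $g=0$, with Hölder's inequality on unit balls, proves (i).

For (ii), put $\mathcal G(u,v)=F(u+v)-F(u)$. Let $\chi$ be Schwartz, with integral one and Fourier support in a ball of radius $\ll c^2$. Set
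$$\mathcal I(z)=\int\mathcal G(U)\,\phi\,\chi(\cdot-z).$$
The function $1_{\mathcal S}-1_{\mathcal S}*\chi$ decays rapidly as $\ell$ moves away from the endpoints of $I$. By (i), its contribution is $\lessapprox1$. It remains to bound $\int_{\mathcal S}|\mathcal I|$.

### 3.3. Radiation requires two directions

Define the metric $d_m(\omega,\omega')=\min(1,m^{1/2}|\omega-\omega'|)$. For $m\le m'$ and a large constant $C_1$, put
$$b_{m,m'}^2=\sum_{\substack{m_\nu=m,\ m_{\nu'}=m'\\|\omega_\nu-\omega_{\nu'}|\ge2C_1/m}}\rho_\nu\rho_{\nu'}\,d_m(\omega_\nu,\omega_{\nu'}).$$

**Lemma 3.3.** *Pointwise,*
$$|\mathcal I|\lessapprox\phi^*\sum_{m\le m'}\Big(m^{-p/8}(a_ma_{m'})^{p/2}+b_{m,m'}^{p/2}\Big).$$

*Proof.* Work at $z=0$, and put $\psi=\chi\phi$. Then $|\psi|\lesssim\phi^*(0)\varpi$. Introduce measures on the sphere,
$$\pi_m=\sum_\nu\min(1,m_\nu/m)^2\rho_\nu\,\delta_{\omega_\nu},$$
and let $A_m^2$ be their total masses. These measures decrease with $m$.

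*Step 1: differences.* Let $U'$ be either $U(\cdot+h(1,\omega))$, with $|\omega|=1$, or $(u,0)$, in which case set $h=0$. Denote frequency blocks by $U_m$. We claim that
$$\Big|\int(\mathcal G(U)-\mathcal G(U'))\psi\Big|\lesssim\langle h\rangle^C\phi^*\sum_mA_m^{p-1}\|U_m-U_m'\|_{L^2(\varpi)}.\tag{3.6}$$
Write the difference as $H\cdot(U-U')$, where $H=\int_0^1\mathcal G'(U'+\theta(U-U'))\,d\theta$. For $m=1$, use $|H|\lesssim(|U|+|U'|)^{p-1}$.

For $m>1$, the function $(U_m-U_m')\psi$ has spatial frequencies at least $m/2$. We may therefore replace $H$ by an average of $H-H(\cdot-(0,y))$ against a Schwartz kernel of scale $1/m$. Now $\mathcal G'$ is Hölder continuous of order $p-1$, and
$$\|U-U(\cdot-(0,y))\|_{L^2(\varpi)}\lesssim\langle my\rangle^CA_m.$$
The same holds for $U'$, with a factor $\langle h\rangle^C$. Hölder's inequality gives (3.6).

*Step 2: a bound for every direction.* For every unit vector $\omega$,
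$$|\mathcal I|\lesssim\phi^*\sum_mA_m^{p-1}\Big[\Big(\int d_m(\cdot,\omega)^2\,d\pi_m\Big)^{1/2}+\frac{a_m}m\Big].\tag{3.7}$$
If $\omega$ is within $c/2$ of the directions of $\phi$, it is separated from those of $v$. Then (3.7) follows from (3.6) with $U'=(u,0)$, since $\mathcal G(U')=0$.

Otherwise $(1,\omega)\cdot\zeta$ is bounded away from zero for $\zeta\in\operatorname{supp}\hat\psi$. Hence there is a fixed Schwartz function $\eta$ of integral one with $\int\eta(h)\psi(\cdot-h(1,\omega))\,dh=0$. It follows that
$$\mathcal I=\int\eta(h)\int\big(\mathcal G(U)-\mathcal G(U(\cdot+h(1,\omega)))\big)\psi\,dz\,dh.$$
Near the cube $\nu\ne0$, the multiplier $1-e^{ih(\xi\cdot\omega-|\xi|)}$ and its derivatives are
$$O\big(\langle h\rangle^C(d_{m_\nu}(\omega_\nu,\omega)+1/m_\nu)\big).$$
The piece $\nu=0$ is bounded trivially. Orthogonality and (3.6) give (3.7).

*Step 3: choice of direction.* Let $\Lambda>0$ satisfy $\Lambda^4\geq\max_m\iint d_m\,d\pi_m\,d\pi_m$. We find $\omega$ such that, for all $m$,
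$$A_m^{p-1}\Big(\int d_m(\cdot,\omega)^2d\pi_m\Big)^{1/2}\lessapprox\Lambda^p.\tag{3.8}$$
This is automatic when $A_m<\Lambda$. Let $m_*$ be the largest $m$ with $A_m\ge\Lambda$. For $m\le m_*$, choose $\omega^m$ with $\int d_m(\cdot,\omega^m)\,d\pi_m\le\Lambda^4/A_m^2$. Then
$$\int\sum_{m\le m_*}A_m^2\,d_m(\cdot,\omega^m)\,d\pi_{m_*}\lessapprox\Lambda^4.$$
Since $\pi_{m_*}$ has mass at least $\Lambda^2$, some $\omega$ satisfies $d_m(\omega,\omega^m)\lessapprox\Lambda^2/A_m^2$ for all $m\le m_*$. By the triangle inequality, the left side of (3.8) is $\lessapprox A_m^{p-2}\Lambda^2\le\Lambda^p$.

Finally, $\min(1,m'/m)^2d_m\le d_{m'}$, so we can take
$$\Lambda^4=C\sum_{m\le m'}\big(m^{-1/2}a_m^2a_{m'}^2+b_{m,m'}^2\big).$$
The last term of (3.7) satisfies $A_m^{p-1}a_m/m\lessapprox m^{-1}\max_{m'}(a_ma_{m'})^{p/2}$. ∎

Since $\delta<p/8$, (3.5) with $g=\delta$ handles the first term in Lemma 3.3. The next lemma completes the proof of Proposition 3.1.

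### 3.4. Crossing waves

**Lemma 3.4.** $\int_{\mathcal S}b_{m,m'}^{p/2}\phi^*\lessapprox L^\beta$.

*Proof.* Write $b=b_{m,m'}$ and $\bar m=(mm')^{1/2}$. We may assume $m>1$, since otherwise $b=0$. By homogeneity, normalize the data of each of the two blocks in $L^2$. The goal becomes $\bar m^{ps}L^\beta$. From now on, $\nu,\nu'$ range over these two blocks. Define
$$V_\nu=\sum_{|\omega_{\nu'}-\omega_\nu|\ge C_1/m}\rho_{\nu'}\,d_m(\omega_\nu,\omega_{\nu'}),$$
$$\mathcal C_R(g_1,g_2)=\sup_{z_0}\int_{|y|\le R}\int g_1(z)\,g_2(z+z_0+(0,y))\,dz\,dy.$$

*Step 1: an interaction bound.* We have
$$\sum_\nu\mathcal C_R(\rho_\nu,V_\nu)\lesssim\bar m^{1/2}R.\tag{3.9}$$
Indeed, let $\theta=|\omega_\nu-\omega_{\nu'}|\ge C_1/m$, and choose the first coordinate along $\omega_\nu-\omega_{\nu'}$. Fix the other components of $\xi$ and $\xi'$. On the two cubes, the map
$$(\xi_1,\xi_1')\mapsto(\xi_1+\xi_1',\ |\xi|+|\xi'|)$$
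is injective with Jacobian $\gtrsim\theta$. Plancherel's theorem gives, for every $a$,
$$\int\!\!\int_{x_1-x_1'=a}|e^{-it|\nabla|}f_\nu(x)|^2\,|e^{-it|\nabla|}f_{\nu'}(x')|^2\lesssim\theta^{-1}\|f_\nu\|_2^2\|f_{\nu'}\|_2^2.$$
This is unaffected by translating either wave. Integrate in $a$, average against $\varpi$, and use $d_m\le\bar m^{1/2}\theta$ to get (3.9).

*Step 2: level sets.* We have $b\le a_ma_{m'}$ and $a_m,a_{m'}\lesssim1$. The set $\{b\le N^{-C}\}$ is negligible, by (3.2) and Cauchy–Schwarz. Split the rest of $\mathcal S$ into $\lessapprox1$ sets $E$ on which
$$b\sim\mu,\qquad a_i^2\le a_j^2\sim B,\qquad\text{where }\{i,j\}=\{m,m'\}.$$
Then $\lambda:=\mu|E|\lesssim L$, and each time slice of $E$ has measure $\lesssim1/\mu$.

The triangle inequality on the sphere gives $b^2\le4a_j^2V_\nu$ for every $\nu$. Hence, on $E$,
$$\mu^2/B\lesssim V_\nu\lesssim B,\qquad\sum_{m_\nu=i}\rho_\nu V_\nu\gtrsim\mu^2.\tag{3.10}$$
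With $k$ from (2.2), define $J$ and $D$ by
$$J=\frac{\bar m^{1/2}}{\mu^2|E|},\qquad D^{\frac{n-1}2-k}=\mu^{k-1}J^k.\tag{3.11}$$
By (3.9) with $R=1$ we have $J\gtrsim1$, and so $D\gtrsim1$.

*Step 3: a $TT^*$ estimate.* Let $l\in\{m,m'\}$. Suppose that functions $g_\nu\ge0$, indexed by the block $l$, satisfy
$$\sum\|g_\nu\|_2^2\lesssim\Gamma,\qquad\sum\mathcal C_R(g_\nu,g_\nu)\lesssim\Gamma\min(\mu^{-1},JR).\tag{3.12}$$
Then
$$\Big(\sum\int\rho_\nu^{1/2}g_\nu\Big)^2\lesssim lD\Gamma.\tag{3.13}$$
To see this, regard $\rho_\nu^{1/2}$ as the norm of an $L^2(\varpi)$-valued wave, and apply $TT^*$. Use unitarity for time differences below $lD$, and (3.4) for larger ones. This gives
$$\Big(\int\rho_\nu^{1/2}g_\nu\Big)^2\lesssim l\|f_\nu\|_2^2\Big(D\|g_\nu\|_2^2+\sum_{R\gtrsim D\text{ dyadic}}R^{1-\frac{n-1}2}\mathcal C_R(g_\nu,g_\nu)\Big).$$
Now $\min(\mu^{-1},JR)\le D^{\frac{n-1}2-k}R^k$ and $1+k<\frac{n-1}2$. Summing in $R$ and applying Cauchy–Schwarz in $\nu$ proves (3.13). The same argument applies to $\phi^*$, with $l=1$.

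*Step 4: three applications.* By (3.10), $\sum_\nu\rho_\nu(z)V_\nu(z')\gtrsim\mu^2$ for all $z,z'\in E$. By (3.9) and the slice bound, $1_E$ therefore satisfies (3.12) with $\Gamma=|E|$. Thus
$$\int_E\phi^*\lesssim(D|E|)^{1/2}.\tag{3.14}$$

Next, suppose that for some $\sigma>0$,
$$0\le W_\nu\lesssim1_E\min(1,\sigma V_\nu),\qquad X:=\sum_{m_\nu=l}\int\rho_\nu W_\nu\gtrsim\sigma\mu^2|E|.$$
For $g_\nu=\rho_\nu^{1/2}W_\nu$ we have
$$2g_\nu(z)g_\nu(z')\le(\rho_\nu(z)+\rho_\nu(z'))W_\nu(z)W_\nu(z').$$
The slice bound and (3.9) give (3.12) with $\Gamma=X$. Hence $X\lesssim lD$.

- Taking $l=j$, $W_\nu=1_E$ and $\sigma=B/\mu^2$ gives $B|E|\lesssim jD$.
- Taking $l=i$, $W_\nu=1_EV_\nu/B$ and $\sigma=1/B$ gives $\mu^2|E|/B\lesssim iD$.

Multiplying these bounds yields $\lambda\lesssim\bar mD$. By (3.14), (3.11) and (2.1),
$$\begin{aligned}\int_Eb^{p/2}\phi^*&\lesssim\mu^\alpha(\lambda D)^{1/2}=\lambda^{\frac12-2\delta}\,\bar m^\delta\,D^{2\delta-\frac{(n-1)\alpha-1}2}\\&\lesssim\lambda^{\frac12-2\delta}\,\bar m^\delta\,D^{\delta-ps}\lesssim\bar m^{ps}\lambda^\beta\lesssim\bar m^{ps}L^\beta.\qquad∎\end{aligned}$$

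## 4. Proof of Theorem 1(a)

Following [T], but with a different normalization, put
$$\|f\|_{X_N^{r,c}}=\Big(\sum_Q|Q|\Big(\frac1{|Q|}\int_Q|f|^c\Big)^{r/c}\Big)^{1/r},$$
where $Q$ runs over the dyadic cubes of side $1/N$. We will use the elementary bounds
$$\|f\|_{X_N^{r,c}}\le\|f\|_r\quad(c\le r),\qquad\|P_Nf\|_b\lesssim N^{\frac na-\frac nb}\|f\|_{X_N^{a,1}}\quad(a\le b).\tag{4.1}$$
We show that Duhamel terms satisfy better bounds than free waves in these spaces when $c<2$.

### 4.1. A consequence of decoupling

Let $r_d=\frac{2(n+1)}{n-1}$. We use the local form of the cone decoupling theorem [BD, Theorem 1.2]. Suppose the waves $\psi_\tau$ have frequencies $\sim1$ in boundedly overlapping sectors of aperture $\sim1/K$. Then on any ball $B$ of radius $K^2$,
$$\Big\|\sum\psi_\tau\Big\|_{L^{r_d}(B)}\lesssim K^{o(1)}\Big(\sum\|\psi_\tau\|_{L^{r_d}(w_B)}^2\Big)^{1/2}.\tag{4.2}$$
The weight $w_B$ decays away from $B$ at any prescribed polynomial rate.

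Let $I_R=[R/2,R]$ for dyadic $1/M<R\le1$, and let $I_{1/M}=[0,1/M]$.

**Lemma 4.1.** *For $1\le N\le M$,*
$$\|e^{\pm it|\nabla|}P_Mf\|_{L^{r_d}(I_R\times\mathbb R^n)}\lessapprox M^{1/2}(N/M)^{\frac1{n+1}}\|f\|_{X_N^{2,r_d}}.$$

*Proof.* Write $r=r_d$ and rescale to frequency one. The cubes now have side $B=M/N$. We write $R\geq1$ for the rescaled time, $X^{2,c}$ for the rescaled spaces and $\psi$ for the wave.

Decompose $\psi=\sum\psi_\omega$ smoothly into sectors of aperture $R^{-1/2}$. Fix a large integer $J$, put $K=R^{1/(2J)}$, and group these sectors into nested sectors $\tau$ of aperture $K^{-j}$, $0\le j\le J$. For a sector with centre $e$ and aperture $\varrho$, put
$$|z|_\tau=\varrho^2|t|+|x\cdot e-t|+\varrho|x-(x\cdot e)e|.$$
Then $|z|_\omega\lesssim|z|_\tau$ for $\omega\subset\tau$. Define
$$h_\omega(t,x)=R^{-\frac{n-1}2}\int\frac{|f(y)|^2\,dy}{(1+K^{-2}|(t,x-y)|_\omega)^{10n}},\qquad h_\tau=\sum_{\omega\subset\tau}h_\omega.$$
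Integration by parts in the kernel and Cauchy–Schwarz give $|\psi_\omega|^2\lesssim\langle t/R\rangle^Ch_\omega$. For a large $C_2$, set
$$\mathcal E_j=\sum_{\tau\text{ of level }j}\int|\psi_\tau|^rh_\tau^{1-r/2}\,\langle t/(K^2R)\rangle^{-C_2}\,dz.$$
Then $\mathcal E_J\lesssim K^CR\|f\|_2^2$, with $C$ independent of $J$.

For the children $\tau'$ of $\tau$, the weights $h_{\tau'}$ and the time weight are essentially constant on translates of $\{|z|_\tau\le K^2\}$, and vary polynomially between translates. On each translate, apply (4.2) after the rescaling (3.3). Then use Hölder's inequality in the form
$$\Big(\sum x_{\tau'}^2\Big)^{r/2}\le h_\tau^{r/2-1}\sum x_{\tau'}^rh_{\tau'}^{1-r/2}.$$
Summing gives $\mathcal E_j\lesssim K^{o(1)}\mathcal E_{j+1}$.

Let $t\in I_R$ and $\Lambda\ge1$. The inequality $|(t,x)|_\omega\le\Lambda$ holds for $O(\Lambda^{n-1})$ sectors, and only if $||x|-t|\lesssim\Lambda^2$. The integral of $\langle|x|-t\rangle^{-2}$ over a cube of side $B$ is $O(B^{n-1})$. Hence
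$$\sum_\omega h_\omega\lesssim K^CR^{-\frac{n-1}2}B^{-1}\|f\|_{X^{2,\infty}}^2.$$
Since $r/2-1=2/(n-1)$ and $J$ is arbitrary,
$$\|\psi\|_{L^r(I_R\times\mathbb R^n)}\lessapprox B^{-\frac1{n+1}}\|f\|_2^{2/r}\|f\|_{X^{2,\infty}}^{1-2/r}.$$

Finally, decreasing rearrangement on each cube gives $f=\sum_{i\geq0}f_i$, where $f_i$ occupies at most a fraction $2^{-i}$ of each cube and
$$\|f_i\|_{X^{2,\infty}}\lesssim2^{i/r}\|f\|_{X^{2,r}},\qquad\|f_i\|_2\lesssim2^{i/r-i/2}\|f\|_{X^{2,r}}.$$
Apply the preceding estimate for $i\lesssim\log M$, and the Strichartz estimate to the remaining terms. ∎

### 4.2. The iteration spaces

Work on $[0,T]$ with $T\le1$, and let $\Box^{-1}$ be the Duhamel operator. Put $1/c(g)=\frac12+g$. Define
$$\|u\|_{Z_g}=\sup_NN^{s-\gamma(s+g)-\varepsilon/4}\|u\|_{L_t^{1/(s+g)}X_N^{r(s+g),c(g)}},\qquad g\in\{0,\delta\},$$
$$\|G\|_{Y_\kappa,N}=N^{s-1+\gamma\kappa}\|P_NG\|_{L_t^{1/(1-\kappa)}L_x^{r(\kappa)'}}.$$
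Let $W$ be the Banach space of functions with zero Cauchy data and norm
$$\|w\|_W=\|(w,\partial_tw)\|_{C_t\mathcal H^s}+\sup_N\|\Box w\|_{Y_{1/2+\delta},N}.$$

**Lemma 4.2.** *Free solutions satisfy $\|u\|_{Z_0}\lesssim\|u[0]\|_{\mathcal H^s}$. Moreover, $\|w\|_{Z_0}+\|w\|_{Z_\delta}\lesssim\|w\|_W$.*

*Proof.* Normalize the right sides to one, and write $w$ for either function. It suffices to prove that, for $M\ge N$ and $\kappa=s+g$,
$$\|P_Mw\|_{L_t^{1/\kappa}X_N^{r(\kappa),c(g)}}\lessapprox M^{-s}N^{\gamma\kappa}(M/N)^{\kappa-g}.\tag{4.3}$$
Indeed, this handles $N\le M\le N^C$. For $M>N^C$, use $\|f\|_{X_N^{r,c}}\le N^{n/2}\|f\|_2$. For $M<N$, use (4.1) and (4.3) at scale $1/M$.

For free solutions, (4.3) with $g=0$ is Tao's two-scale Strichartz estimate [T, §3]. It also follows by rescaling the bound for $a_m$ in §3.2.

For $w\in W$ we may assume $M>1$. Consider the inequality
$$\Big\|\int_{I_R}e^{\pm it|\nabla|}P_MG\,dt\Big\|_{X_N^{r(\kappa),c(g)}}\lessapprox M^{\gamma\tilde\kappa}N^{\gamma\kappa}\Big(\frac MN\Big)^{\kappa-g}R^{\frac1{r(\tilde\kappa)}-\kappa-\tilde\kappa}\|G\|_{L_{t,x}^{r(\tilde\kappa)'}}.\tag{4.4}$$
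It holds at the following triples $(\tilde\kappa,\kappa,g)$:

- $(0,0,0)$, by unitarity.
- $(1/r_d,0,0)$, by the Strichartz estimate.
- $(1/r_d,0,\frac1{n+1})$, by Lemma 4.1 and duality.
- $(\frac{n-1}4,\frac{n-1}4,g)$ for $0\le g\le\frac12$, by the kernel bound $M^n(MR)^{-\frac{n-1}2}\langle M(|x|-t)\rangle^{-10n}$.

By interpolation, it holds on their convex hull. Fix $\tilde\kappa=\frac12+\delta$ and put $g_1=\frac{1+2\delta}{n-1}$. The corresponding slice of the hull is $\delta+g_1\le\kappa\le\tilde\kappa$, $0\le g\le g_1$.

Split the Duhamel integral according to $t-t'\in I_R$. If $\kappa+\tilde\kappa\le1$, the Hölder and Young inequalities in time cancel the power of $R$ in (4.4). Summing over $R$ proves (4.3) on the rectangle
$$\delta+g_1\le\kappa\le\tfrac12-\delta,\qquad0\le g\le g_1.$$
The rectangle is nonempty because $\delta<\frac{n-3}{4n}$.

The $C_t\mathcal H^s$ norm gives (4.3) at $(\kappa,g)=(0,0)$. By Hölder's inequality, (4.3) holds on the convex hull of this point and the rectangle. Lemma 2.1 gives $s+\delta<\frac12-\delta$, $\delta<g_1$ and $\delta^2<sg_1$. Therefore this hull contains $(s,0)$ and $(s+\delta,\delta)$. ∎

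**Lemma 4.3.** *If $|G|\le|u|^{p-1}|w|$ and $g\in\{0,\delta\}$, then*
$$\|G\|_{Y_{1/2+\delta-g},N}\lesssim T^\beta N^{-\varepsilon/2}\|u\|_{Z_0}^{p-1}\|w\|_{Z_g}.$$

*Proof.* Put $\kappa=\frac12+\delta-g$ and $\frac1a=\frac p2-\frac{2(ps+g)}{n-1}$. Since $\alpha+\frac12+g<1$, Hölder's inequality gives
$$\|G\|_{L_t^{1/(1-\kappa)}X_N^{a,1}}\lesssim T^\beta N^{\gamma(ps+g)-ps+\varepsilon/2}\|u\|_{Z_0}^{p-1}\|w\|_{Z_g}.$$
By (2.1), $a\le r(\kappa)'$. Applying (4.1) costs a factor $N^{n\alpha-(\gamma+1)(ps+\delta+1/2)}$. The total exponent of $N$ is $1-s-\gamma\kappa-\varepsilon/2$, as required. ∎

### 4.3. The contraction

The endpoint Strichartz estimate [KT] bounds $P_N\Box^{-1}G$ in $C_t\mathcal H^s$ by $C\|G\|_{Y_{1/2},N}$. Thus Lemma 4.3 gives
$$\|\Box^{-1}(F(u)-F(u'))\|_{W\cap C_t\mathcal H^{s+\varepsilon/4}}\lesssim T^\beta\big(\|u\|_{Z_0}+\|u'\|_{Z_0}\big)^{p-1}\|u-u'\|_{Z_0\cap Z_\delta}.\tag{4.5}$$

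Let $u_{\rm lin}$ be a free solution with data of norm $R$. Its part with $|\xi|\le1$ lies in $Z_0\cap Z_\delta$ and can be removed using (4.5). To the remaining part apply Proposition 3.1, and Lemma 4.3 with $g=0$. We obtain
$$\|\Box^{-1}F(u_{\rm lin})\|_{W\cap C_t\mathcal H^{s+\varepsilon/4}}\lesssim R^p.$$
By (4.5) and Lemma 4.2, the map $w\mapsto\Box^{-1}F(u_{\rm lin}+w)$ is a contraction on a ball of radius $CR^p$ in $W$, for small $T=T(R)$. This gives a solution in $C_t\mathcal H^s\cap Z_0$.

For any solution in this class, Lemma 4.3 gives $u-u_{\rm lin}\in W$. Uniqueness follows from (4.5) on short intervals.

For fixed $w$, the iterate is bounded in $C_t\mathcal H^{s+\varepsilon/4}$. It is Lipschitz in the data with values in $C_t\mathcal H^{-n}$, and also for the second term of the $W$ norm. By interpolation it is Hölder continuous in the data with values in $W$, uniformly in $w$. Hence so is the fixed point. This proves Theorem 1(a). ∎

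For small $R$ we may take any $T\le1$, and (4.5) also gives
$$\|u-u_{\rm lin}-\Box^{-1}F(u_{\rm lin})\|_{C_tH^s}\lesssim R^{2p-1}.\tag{4.6}$$

## 5. The new obstructions

We begin with two observations, which are also used in Section 6.

**Replication.** Suppose that for each small $T$ there is a sequence of solutions with $C_c^\infty$ data such that
$$\|u[0]\|_{\mathcal H^s}\to0,\qquad\|u(T)\|_{H^s}/\|u[0]\|_{\mathcal H^s}\to\infty.\tag{5.1}$$
Then norm inflation holds. Indeed, by finite propagation speed a sum of $j$ widely separated translates is a solution, and both norms are multiplied by $\sim j^{1/2}$. Adding a distant translate of this solution to a $C_c^\infty$ approximation of any given datum yields inflation at every datum, in the sense of [FO].

**Four-wave resonance.** Let $\mathbb E$ denote the average over $(\varphi_1,\varphi_2,\varphi_3)\in\mathbb T^3$, and put
$$H(A_1,A_2,A_3)=\mathbb E\Big[F\Big(\sum_jA_j\cos\varphi_j\Big)\cos(\varphi_1+\varphi_2-\varphi_3)\Big].$$
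Then $H(A_1,A_2,0)=0$. For $A_1,A_2>0$,
$$\pm\partial_3H(A_1,A_2,0)=\frac p2\,\mathbb E\big[|A_1\cos\varphi_1+A_2\cos\varphi_2|^{p-1}\cos\varphi_1\cos\varphi_2\big]>0,\tag{5.2}$$
because $|x+y|>|x-y|$ when $xy>0$.

### Proof of Theorem 1(b) when $s_*>\max(0,s_L)$

Here $n\ge4$. Put $\tau=t+x_1$, $v=t-x_1$ and $y=(x_2,\dots,x_n)$, so that $\Box=4\partial_\tau\partial_v-\Delta_y$. We first work in rescaled variables, on $0\le t\le TN$. Let
$$m\in\{N,N^2\},\qquad K=Nm^{-1/2},\qquad Y=(y_1/K,y_2,\dots,y_{n-1}).$$
The phases
$$\varphi_{1,2}=mv+\tau\pm2m^{1/2}y_1,\qquad\varphi_3=2mv$$
are characteristic. So is $\varphi_1+\varphi_2-\varphi_3=2\tau$, which has frequency $\sim1$.

Fix a nonzero Schwartz function $A\ge0$ with compact Fourier support. Let $u_j$ be the free solution, given by a Fourier integral in $(v,y)$, that equals $A(v,Y)\cos\varphi_j$ on $\tau=0$. Its $\tau$-frequency differs from that of $\varphi_j$ by $O(m^{-1/2}K^{-1}+m^{-1})=O(1/N)$. The same bound holds for all derivatives in the variables dual to $(v,Y)$. Integration by parts gives, for $N\ge1/T$,
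$$|u_j-A(v,Y)\cos\varphi_j|\lesssim_C T\langle(v,Y)\rangle^{-C}.$$
Put $u_{\rm lin}=u_1+u_2+cu_3$, where $c$ is chosen by (5.2) so that $H(1,1,c)\ne0$. Its frequencies are $\sim m$, and its data have $\mathcal H^\sigma$ norm $\sim m^\sigma K^{1/2}$.

Let $\chi_1,\chi_2$ be smooth probability densities supported within $c'$ of the origin. With $\zeta_K=(\zeta_1/K,\zeta_2,\dots)$, define the wave
$$\phi=\iint e^{-i(\omega\tau+\zeta\cdot Y+|\zeta_K|^2v/(4\omega))}\,TN\chi_1(TN(\omega-2))\,\chi_2(\zeta)\,d\omega\,d\zeta.$$
It has frequencies $\sim1$, and $\|\phi(0)\|_2\sim_{c'}(TNK)^{1/2}$. On our time interval, $|\phi-e^{-2i\tau}|\lesssim c'\langle(v,Y)\rangle$. Averaging over $\tau$ and the fast variables $mv$ and $NY_1$ gives, as $N\to\infty$,
$$\frac1{TNK}\int_0^{TN}\!\!\int F(u_{\rm lin})\phi=H(1,1,c)\int A^p+O(T+c')+o(1).$$
For small $T$ and $c'$, this is bounded away from zero.

Stationary phase in $\zeta_2,\dots,\zeta_{n-1}$ gives $|\phi(2TN-t,x)|\lesssim_{c'}\langle2TN-\tau\rangle^{-1}$. So this reflected wave pairs with $F(u_{\rm lin})$ to give only $O(K\log N)$. Let $w_1=\Box^{-1}F(u_{\rm lin})$. Green's identity with the free solution $\phi(t)-\phi(2TN-t)$ now yields
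$$\|P_{\lesssim1}w_1(TN)\|_2\gtrsim(NK)^{1/2}\sim N^{1/2}m^{-p\sigma}K^{-\alpha}\,\|u_{\rm lin}[0]\|_{\mathcal H^\sigma}^p.$$
The factor on the right is $N^{1/2-2p\sigma}$ for $m=N^2$, and $N^{1/2-p\sigma-\alpha/2}$ for $m=N$. Choose the larger one and undo the rescaling. For data of norm $R$ in $\mathcal H^\sigma$, with frequencies $\gtrsim N^2$, we get
$$\|P_{\lesssim N}w_1(T)\|_{H^\sigma}\gtrsim R^pN^{-\theta},\qquad\theta=\min(p\sigma,\alpha/2)-\delta_0(\sigma).$$

Now let $0\le s<s_*$. As $\sigma\downarrow s_*$, we have $\delta_0(\sigma)>0$ and $\theta\downarrow0$. Fix $\sigma\in(s_*,s_T)$ with $3\theta<\sigma-s$, and take $R^{p-1}=N^{-2\theta}$. By (4.6) at regularity $\sigma$, the true solution satisfies $\|P_{\lesssim N}u(T)\|_{H^\sigma}\gtrsim RN^{-3\theta}$. Therefore
$$\|u(T)\|_{H^s}\gtrsim RN^{-3\theta-(\sigma-s)},\qquad\|u[0]\|_{\mathcal H^s}\lesssim RN^{-2(\sigma-s)}.$$
The data decay rapidly outside $|x|\lesssim N^{-1/2}$. A fixed smooth cutoff changes them by $O(N^{-C})$ for every $C$, and by Hölder continuity the same is true of the solution. This proves (5.1). ∎

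## 6. Proof of Theorem 2

We construct a solution in which three waves create a fourth, travelling almost in the direction $-e_1$. A Lorentz boost then makes the frequency of the fourth wave much lower than those of the others.

Let $F(u)=-|u|^{p-1}u$. In Steps 1 and 2, modify $F$ for $|u|\ge20$ so that it is odd, $C^1$ and globally Lipschitz. The solutions will not reach this range.

Let $q$ be a large power of $3$, and put
$$a=(1,1)/\sqrt2,\qquad b=(\cos\psi,\sin\psi),\qquad\sin\psi=1/(\sqrt2\,q).$$
Then $a\cdot b=(1+\sqrt{2q^2-1})/(2q)$ is irrational, since $2q^2-1\equiv2\pmod3$. Let $c_1,\dots,c_4$ be the first components of $a,-a,b,-b$. Thus $-1<c_4<c_2<c_1<c_3<1$, and the $c_j$ are separated from one another uniformly in $q$. Constants are independent of $q$ unless indicated.

### Step 1. Profiles

For $(\theta_0,\theta_1,\theta_2)\in\mathbb T^3$, put $\varphi_{1,2}=\theta_0\mp\theta_1$ and $\varphi_{3,4}=\theta_0\mp\theta_2$. Any three of these phases are independent, and $\varphi_4=\varphi_1+\varphi_2-\varphi_3$. Let $\Pi_j$ be conditional expectation given $\varphi_j$. Consider
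$$2(\partial_t+c_j\partial_{x_1})\partial_\varphi\sigma_j=\Pi_jF(\sigma),\qquad\sigma=\sum_{j=1}^4\sigma_j(t,x_1,\varphi_j),\tag{6.1}$$
with $\sigma_j(\varphi+\pi)=-\sigma_j(\varphi)$. On such functions $\partial_\varphi^{-1}$ is bounded in the sup norm. Picard iteration along characteristics gives a unique global continuous solution, which is $C^1$ in $\varphi$.

By independence and oddness,
$$\Pi_jF(\sigma)=0\quad\text{wherever }\sigma_j\text{ and one other profile vanish}.\tag{6.2}$$

Let $0\le A\le1$ be a smooth bump with $A(0)=1$. Take $\sigma_j(0)=A_j(x_1)\cos\varphi$, where
$$A_j(x_1)=\epsilon_j\,A\Big(\frac{x_1/t_0+0.8+c_j}r\Big),\qquad(\epsilon_j)=(1,1,c,0).$$
Here $r,c,t_0$ are small constants, chosen in that order. The three packets start in $x_1<0$, and meet at $(t,x_1)=(t_0,-0.8t_0)$, where $\tau=t+x_1=0.2t_0$.

By (6.2), the supports move along their characteristics until they meet. At that time they lie in an interval of length $O(rt_0)$. Afterwards, $\sigma_1$ and $\sigma_3$ vanish to the left of the line of speed $c_1$ through its left endpoint. Likewise, $\sigma_2$ and $\sigma_4$ vanish to the right of the line of speed $c_2$ through its right endpoint. Both properties are preserved by the iteration, again by (6.2).

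After time $O(rt_0)$ the two pairs are separated, and each support is again transported. After a further time $O(rt_0)$, all four supports are disjoint. For small $r$, this all occurs before $t=2t_0$ and within $\tau>0$. In particular,
$$\sigma=0\quad\text{on }\{\tau=0,\ t\ge2t_0\}.\tag{6.3}$$

On $[0,2t_0]$, each $\partial_\varphi\sigma_j$ differs by $O(t_0)$ from its free transport. Hence the average of $\partial_\varphi\sigma_4\cos\varphi$ at time $2t_0$ equals
$$\tfrac12\int H(A_1,A_2,A_3)\,dt+O(t_0^2).$$
The integral is along a characteristic of speed $c_4$, and the $A_j$ are freely transported. By (5.2), for small $c$ the main term has size $\gtrsim_{r,c}t_0$ on characteristics near the meeting point. Fix $t_0$ small. Then $\|\sigma_4(2t_0,x_1)\|_{L^2_\varphi}\gtrsim1$ on an interval of length $\gtrsim1$.

For $t\ge2t_0$, each profile solves $2\frac d{dt}\partial_\varphi\sigma_j=F(\sigma_j)$ along characteristics. This conserves $\int|\partial_\varphi\sigma_j|^2d\varphi$ and $\int|\sigma_j|^{p+1}d\varphi$, because
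$$\int F(\sigma_j)\,\partial_\varphi\sigma_j=\int F(\sigma_j)\,\partial_\varphi^{-1}F(\sigma_j)=0.$$
The first law gives $|\sigma|\le4\pi$ for all time. The second then preserves the lower bound on $\|\sigma_4\|_{L^2_\varphi}$.

### Step 2. Exact solutions

We claim that, for fixed $q$, there are solutions of $\Box u_\lambda=\lambda F(u_\lambda)$ on $\mathbb R^{1+2}$ such that
$$u_\lambda(t,x)-\sigma(t,x_1,\lambda t,\lambda a\cdot x,\lambda b\cdot x)\to0\qquad(\lambda\to\infty),\tag{6.4}$$
uniformly on bounded intervals of nonnegative times.

Seek $u_\lambda=U_\lambda(t,x_1,\lambda a\cdot x,\lambda b\cdot x)$, where $U_\lambda(t)$ is a function on $\mathbb R\times\mathbb T^2$. Its Cauchy data are $(\sigma,\lambda\partial_{\theta_0}\sigma)$ at $t=\theta_0=0$. The equation becomes
$$U_\lambda=U_\lambda^{\rm lin}+\int_0^t\lambda\mathcal A^{-1}\sin((t-t')\mathcal A)\,F(U_\lambda)\,dt',\tag{6.5}$$
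where $\mathcal A$ has symbol $|\xi e_1+\lambda\mathbf k|$ and $\mathbf k=k_1a+k_2b$.

Since $F$ is odd, only modes with $k_1+k_2$ odd occur. For these, $\mathbf k\cdot e_2=(qk_1+k_2)\sin\psi$ is an odd multiple of $\sin\psi$. Thus $\|\lambda\mathcal A^{-1}\|\le C_q$. By Gronwall's inequality, $U_\lambda$ exists globally and is bounded in $H^1$ on bounded time intervals, uniformly in $\lambda$.

Next, $\sigma|_{\theta_0=\lambda t}$ solves (6.5) up to $o(1)$ in $C_tL^2$. To check this, approximate $F(\sigma)$ in $C_{t,\theta_0}L^2$ by finite sums of modes $h(t,x_1)e^{i(l\theta_0+k_1\theta_1+k_2\theta_2)}$, with $h$ of compact Fourier support in $x_1$. On such a mode,
$$\mathcal A=\lambda|\mathbf k|+\xi\,e_1\cdot\mathbf k/|\mathbf k|+O(1/\lambda).$$
By the Riemann–Lebesgue lemma, only modes with $l^2=|\mathbf k|^2$ survive in the limit. As $a\cdot b$ is irrational, these are exactly the multiples of the $\varphi_j$. A multiple of $\varphi_j$ contributes
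$$\frac{e^{il\varphi_j}}{2il}\int_0^th(t',x_1-c_j(t-t'))\,dt',$$
which is its contribution to the integral form of (6.1). The same expansion handles the linear term. Gronwall's inequality now gives $U_\lambda-\sigma|_{\theta_0=\lambda t}\to0$ in $C_tL^2$.

To obtain uniform convergence, note that
$$\sum_{k_1+k_2\text{ odd}}\int\frac{\lambda^2\,\langle(\xi,k)\rangle^{-3/2}}{|\xi e_1+\lambda\mathbf k|^2}\,d\xi\le C_q.$$
Indeed, the region $|\xi|\le\lambda|\mathbf k|/2$ contributes $O(\sum|k|^{-5/2})$. Its complement contributes $O_q(\lambda^{-1/2}\sum|k|^{-3/2}|qk_1+k_2|^{-1})$. By Cauchy–Schwarz, $\lambda\mathcal A^{-1}$ maps $H^1$ to $C^{1/4}$ uniformly in $\lambda$. So the functions $U_\lambda(t)$ are equicontinuous, and (6.4) follows.

For large $\lambda$ we have $|u_\lambda|<20$, so $u_\lambda$ solves the unmodified equation. It is $C^1$, by the two-dimensional representation formula, and periodic in $x_2$ with period $O_q(1/\lambda)$. It vanishes near $v=t-x_1\le0$, and we extend it by zero to this whole half-space. We regard it as a solution on $\mathbb R^{1+n}$, independent of $x_3,\dots,x_n$.

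### Step 3. Traces on null planes

The characteristics on which $\sigma_4$ is bounded below cross $\tau=1$ in a $v$-interval $I$ with $v\sim q^2$ and $|I|\sim q^2$. The other three profiles cross at $v=O(1)$.

Fix $V=Cq^2$ with $I\subset[0,V/2]$. Let
$$\chi(v,y)=\chi_0(v/V)\,\chi_0(|y|/2V),$$
where $\chi_0\in C_c^\infty(-2,2)$ equals one on $[-1,1]$. Take $\lambda$ large, using (6.4) for $0\le t\le2V$.

By (6.3) and (6.4), the trace $h_0=\chi u_\lambda|_{\tau=0}$ satisfies the first of the bounds
$$\|h_0\|_2\lesssim V^{\frac{n-1}2},\qquad\|\partial_vh_0\|_2\lesssim\lambda V^{\frac{n-1}2}.\tag{6.6}$$
The second follows from the energy flux inequality across $\tau=0$, since the initial energy per unit transverse volume is $O(\lambda^2)$.

Let $h_1=u_\lambda|_{\tau=1}$ and $d=2\pi/(\lambda(1-\cos\psi))\sim q^2/\lambda$. Translating $v$ by $d$ shifts the fourth phase by $\pi$, which reverses the sign of the profile. Hence (6.4) gives, for large $\lambda$,
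$$\|h_1(\cdot+d,\cdot)-h_1\|_{L^2(I\times\{|y|\le V\})}\gtrsim qV^{\frac{n-1}2}.\tag{6.7}$$

### Step 4. The boost

Fix $T>0$; constants may now depend on $T$. For large $\mu$, introduce coordinates $(t',x_1',y')$ by
$$\tau=\frac{t'+x_1'}{2T},\qquad v=2T\mu^2(t'-x_1'),\qquad y=\mu y'.$$
Then $\Box'=\mu^2\Box$, so $Bu_\lambda$ solves (1.1) in these coordinates, where $B=(\lambda\mu^2)^{1/(p-1)}$. As $\mu\to\infty$, the planes $t'=0$ and $t'=T$ converge locally to $\tau=0$ and $\tau=1$.

Let $u$ be the global finite-energy solution with the same Cauchy data as $B\chi u_\lambda$ at $t'=0$. Causally related points satisfy $\Delta\tau,\Delta v\geq0$ and $|\Delta y|^2\le\Delta\tau\,\Delta v$. Thus $u=Bu_\lambda$ on $\{t'=T,\ v\le V,\ |y|\le V\}$. Put
$$\Theta=B\mu^{2s-\frac{n+1}2}\lambda^sV^{\frac{n-1}2}=C_{q,\lambda}\,\mu^{2(s-s_L)}.$$

For large $\mu$, (6.6) and interpolation between $L^2$ and $H^1$ give $\|u(0)\|_{H^s}\lesssim\Theta$. For the velocity, use $\partial_{t'}=-\partial_{x_1'}+T^{-1}\partial_\tau$. The function $\chi\partial_\tau u_\lambda$ is bounded independently of $\mu$, and is supported in a set of $x'$-measure $O_q(\mu^{-n-1})$. By Sobolev embedding, its $H^{s-1}$ norm is $o(\mu^{-(n+1)/2})$. Hence
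$$\|u[0]\|_{\mathcal H^s}\lesssim\Theta.$$

Finally, apply $\|f(\cdot+h)-f\|_2\lesssim|h|^s\|f\|_{H^s}$ with $h=de_1/(2T\mu^2)$. By (6.7),
$$\|u(T)\|_{H^s}\gtrsim q^{1-2s}\Theta.$$

Choose $q$, then $\lambda$, then $\mu$ large. Since $s<s_L<\frac12$, we can make $q^{1-2s}\to\infty$ and $\Theta\to0$. The data are compactly supported, and continuity of the flow in the energy space lets us make them smooth. This proves (5.1) and Theorem 2, and completes the proof of Theorem 1. ∎

## References

[BD] J. Bourgain, C. Demeter, *The proof of the $l^2$ decoupling conjecture*, Ann. of Math. 182 (2015).

[BG] J. Bourgain, L. Guth, *Bounds on oscillatory integral operators based on multilinear estimates*, Geom. Funct. Anal. 21 (2011).

[BT] I. Bejenaru, T. Tao, *Sharp well-posedness and ill-posedness results for a quadratic non-linear Schrödinger equation*, J. Funct. Anal. 233 (2006).

[CCT] M. Christ, J. Colliander, T. Tao, *Ill-posedness for nonlinear Schrödinger and wave equations*, arXiv:math/0311048.

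[CDS] R. Carles, E. Dumas, C. Sparber, *Geometric optics and instability for NLS and Davey–Stewartson models*, J. Eur. Math. Soc. 14 (2012).

[FO] J. Forlano, M. Okamoto, *A remark on norm inflation for nonlinear wave equations*, arXiv:1909.03556.

[GHLW] S. Gan, D. He, X. Li, S. Wu, *On local smoothing estimates for wave equations*, arXiv:2502.05973.

[GIOW] L. Guth, A. Iosevich, Y. Ou, H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).

[GV] J. Ginibre, G. Velo, *The global Cauchy problem for the nonlinear Klein–Gordon equation*, Math. Z. 189 (1985).

[JMR] J.-L. Joly, G. Métivier, J. Rauch, *Coherent and focusing multidimensional nonlinear geometric optics*, Ann. Sci. École Norm. Sup. 28 (1995).

[Ka] L. Kapitanski, *Weak and yet weaker solutions of semilinear wave equations*, Comm. Partial Differential Equations 19 (1994).

[KlT] S. Klainerman, D. Tataru, *On the optimal local regularity for Yang–Mills equations in $\mathbb R^{4+1}$*, J. Amer. Math. Soc. 12 (1999).

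[KT] M. Keel, T. Tao, *Endpoint Strichartz estimates*, Amer. J. Math. 120 (1998).

[LS] H. Lindblad, C. Sogge, *On existence and scattering with minimal regularity for semilinear wave equations*, J. Funct. Anal. 130 (1995).

[T] T. Tao, *Low regularity semi-linear wave equations*, Comm. Partial Differential Equations 24 (1999); arXiv:math/9709222.

[TVV] T. Tao, A. Vargas, L. Vega, *A bilinear approach to the restriction and Kakeya conjectures*, J. Amer. Math. Soc. 11 (1998).
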